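\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ee}{\varepsilon}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\inte}{{\mathrm{int}}\,}
\newcommand{\cl}{{\mathrm{cl}}\,}
\newcommand{\dv}{{\mathrm{div}}\,}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{The Gidas-Ni-Nirenberg theorem for arbitrary convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35B06, 52A20; secondary: 35J92, 49K20}
\keywords{P\'olya-Szeg\H{o} inequality, convex body, Wulff shape, crystalline energy, orthotropic $p$-Laplacian, symmetry}
\maketitle

\begin{abstract}
The anisotropic P\'olya-Szeg\H{o} inequality holds for every convex body $K$ with the origin in its interior, and it yields symmetric minimizers for the energy $\int\Phi(h_{-K}(\nabla u))$. We prove that all nonnegative critical points are symmetric as well. For any continuous nonlinearity, and for solutions either of the Dirichlet problem in $K$ or of finite energy in $\R^n$, every component of every superlevel set is a homothet of $K$. Under mild conditions on the nonlinearity, a positive solution is a function of the gauge distance from a single point. The body $K$ need not be smooth, strictly convex, or origin symmetric, so crystalline energies and the orthotropic $p$-Laplacian are included. In particular, the finite-energy solutions of the critical Sobolev equation are classified for every norm.
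\end{abstract}

\section{Introduction}

Let $K\subset\R^n$ be a convex body containing the origin in its interior and let $\Phi$ be a Young function. The anisotropic P\'olya-Szeg\H{o} inequality asserts that the energy
\begin{equation}\label{energy}
E(u)=\int_{\R^n}\Phi\left(h_{-K}(\nabla u(x))\right)dx
\end{equation}
of a nonnegative function vanishing at infinity cannot go up when each superlevel set is replaced by the dilate of $K$ of the same volume. It is due to Alvino, Ferone, Trombetti, and Lions \cite{AFTL} for $o$-symmetric $K$ and $\Phi(s)=s^p$. Bianchi, Gardner, Gronchi, and Kiderlen \cite[Theorem~7.3]{BGGK} proved it for all $K$, all $\Phi$, and all $K$-smoothing rearrangements. A principal use of the inequality, and of its equality cases \cite{ET}, is to show that minimizers of variational problems are symmetric. These minimizers satisfy an equation
\begin{equation}\label{pde}
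-\dv z=f(u),\qquad z\in\partial(\Phi\circ h_{-K})(\nabla u),
\end{equation}
where $\partial$ denotes the subdifferential. The inequality says nothing about the other solutions of \eqref{pde}.

When $K$ is the unit ball, the other solutions are well understood. Gidas, Ni, and Nirenberg \cite{GNN} proved that a positive solution of $-\Delta u=f(u)$ in a ball that vanishes on the boundary is radial if $f$ is Lipschitz. Brock \cite{Bro} used continuous Steiner symmetrization to show that for degenerate operators and continuous $f$, solutions are still locally radial. Both arguments depend on reflections, and a general convex body admits none. For the same reason, polarization is of no use for anisotropic inequalities, as is noted in \cite{BGGK}.

The known substitute, due to Lions \cite{Lio}, combines the isoperimetric inequality with Pohozaev's identity. It was developed in \cite{KP,BFK,Ser}, and the most general published result we know is that of Dipierro, Poggesi, and Valdinoci \cite[Theorem~1.5]{DPV}. They take $\Phi(s)=s^p/p$ and a uniformly elliptic $C^2$ norm, and require that $f\ge0$ and that either $p\ge n$ or $\phi\le f\le np\,\phi/(n-p)$ for some nonincreasing $\phi$. In $\R^n$, the extremals of the Sobolev inequality are known for every norm \cite{CNV}. Ciraolo, Figalli, and Roncoroni \cite{CFR} found all positive finite-energy solutions of the corresponding equation when the norm is smooth and uniformly elliptic; see \cite{Le} for work without the energy assumption.

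Ellipticity excludes the most familiar anisotropies. If $K$ is a polytope, the energy is crystalline, \eqref{pde} is a differential inclusion, and even the symmetric solutions are not $C^1$. If $K$ is the unit ball of $\ell_{p/(p-1)}$ and $\Phi(s)=s^p/p$, then \eqref{pde} is the orthotropic equation
$$-\sum_{i=1}^n\partial_i\left(|\partial_iu|^{p-2}\partial_iu\right)=f(u),$$
which for $p\neq2$ is degenerate or singular wherever one partial derivative vanishes.

Our purpose is to prove the theorems of Gidas, Ni, and Nirenberg and of Brock for \emph{every} $K$. Let $f$ be continuous and let $\Phi$ be a strictly convex $C^1$ Young function satisfying \eqref{Phi} below, such as $s^p/p$ with $1<p<\infty$. Let $u\ge0$ be a continuous weak solution of \eqref{pde} of finite energy, either in $K$ with zero boundary values, or in $\R^n$ with $u\to0$ at infinity and the integrability condition \eqref{tail}. We obtain the following results.

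\smallskip
\noindent(a) For $t>0$, each component of $\{u>t\}$ is an open homothet of $K$ (Theorem~\ref{shape}).

\noindent(b) Up to a null set, $\{\nabla u\neq o\}$ is a countable union of annuli $\{r_1<\|x-c\|_K<r_2\}$, on each of which $u$ is a function of $\|x-c\|_K$ (Theorem~\ref{local}).

\noindent(c) If $f\ge0$, or if $f$ satisfies a one-sided Lipschitz-type condition at its zeros, then a positive solution has the form $\varphi(\|x-c\|_K)$, where $\varphi$ solves the usual radial equation (Theorem~\ref{global}).
\smallskip

\noindent Example~\ref{example} shows that (c) fails for general continuous $f$. Since the radial equation does not involve $K$, uniqueness theorems for radial Euclidean solutions carry over to all solutions for all $K$. Corollary~\ref{sobolev} records two instances, one being the critical Sobolev equation.

The core of the proof is Theorem~\ref{firstorder}, a first-order P\'olya-Szeg\H{o} inequality with a remainder, valid for smooth $K$. It comes from a differential inequality in $r$ for the erosion $\min_{x+rK}u$. The constants do not depend on $K$. In Section~\ref{Approx} we approximate a solution for an arbitrary body by near-solutions for smooth bodies, whose remainders tend to zero. Curvatures do not survive this limit. What does survive is a decomposition of Lebesgue measure on each superlevel set into infinitesimal cones, and Lemma~\ref{cones} shows that only disjoint unions of homothets of $K$ admit one. Section~\ref{Symmetry} identifies the centers.

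Several ingredients are borrowed. Integration along normal rays is the method of Montiel and Ros \cite{MR}, made anisotropic in \cite{HLMG}. The quantity we follow along an erosion is Modica's $P$-function \cite{Mod}, and closing the argument with Pohozaev's identity is Lions's idea. Testing a solution against an equimeasurable deformation goes back to Brock, and deformations of superlevel sets made of a dilation and a volume correction appear in \cite{GPSY}. Limits of smooth anisotropies were used for Alexandrov-type theorems in \cite{DMMN,San}.

We do not know whether the finite-energy assumption in $\R^n$ can be dropped for nonsmooth $K$. We have also not treated the partial anisotropic symmetrizations discussed in \cite{BGGK}.

\section{Preliminaries}\label{Prelim}

Throughout, $n\ge2$, $o$ is the origin, $\|\cdot\|$ is the Euclidean norm, $|A|$ is the Lebesgue measure of $A$, and $\nu$ denotes an outer unit normal. The letter $C$ stands for constants that may change. The area and coarea formulas are in \cite{EG}, and facts about convex bodies in \cite{Sch}.

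Let $K$ be a convex body with $o\in\inte K$. Its support function is $h_K(\xi)=\max_{k\in K}\xi\cdot k$, and its gauge is
$$\|x\|_K=\min\{r\ge0:x\in rK\}=\max\{x\cdot e:h_K(e)=1\}.$$
A \emph{$K$-ball} is a set $c+rK$ with $r>0$, and an \emph{open $K$-ball} is the interior of one. We have
\begin{equation}\label{nest}
c+rK\subset c'+r'K\iff\|c-c'\|_K\le r'-r.
\end{equation}
A \emph{$K$-annulus} is a set $\{r_1<\|x-c\|_K<r_2\}$ with $0\le r_1<r_2\le\infty$. We put $H=h_{-K}$ and $H_v=H(\nabla v)$, so that $E(v)=\int\Phi(H_v)$.

We always assume that $\Phi\in C^1[0,\infty)$ is strictly convex and that, for some $q_0$,
\begin{equation}\label{Phi}
\Phi(0)=\Phi'(0)=0,\qquad\lim_{s\to\infty}\Phi'(s)=\infty,\qquad s\Phi'(s)\le q_0\Phi(s).
\end{equation}
The function $\Psi(s)=s\Phi'(s)-\Phi(s)$ is strictly increasing, with $\Psi(0)=0$. The function $f:[0,\infty)\to\R$ is continuous, $F(t)=\int_0^tf$, and $f^\sharp(t)=\max_{[0,t]}|f|$.

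Let $O$ be open, let $v\in C(O)\cap W^{1,1}_{loc}(O)$ have locally finite energy, and let $b$ be locally bounded and measurable. We write $\cL v=b$ in $O$ if
\begin{equation}\label{weak}
\int_O\left(\Phi(H_{v+\phi})-\Phi(H_v)\right)dx\ge\int_Ob\,\phi\,dx
\end{equation}
for all continuous $\phi\in W^{1,1}(O)$ with compact support in $O$. We write $\cL v\ge b$ (or $\cL v\le b$) if \eqref{weak} holds for all such $\phi$ that are nonnegative (or nonpositive, respectively).

If $-\dv z=b$ in the sense of distributions for some measurable $z\in\partial(\Phi\circ H)(\nabla v)$, then $\cL v=b$. This follows from the subgradient inequality after mollifying $\phi$, which \eqref{Phi} permits. When $\Phi\circ H$ is differentiable, $\cL v=b$ is the usual weak formulation.

Let $\Omega=\inte K$ or $\Omega=\R^n$. A \emph{solution} in $\Omega$ is a nonnegative $u\in C(\R^n)\cap W^{1,1}_{loc}(\R^n)$ that vanishes outside $\Omega$, tends to $0$ at infinity, and satisfies $E(u)<\infty$ and $\cL u=f(u)$ in $\Omega$. When $\Omega=\R^n$ we also require that
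\begin{equation}\label{tail}
f(0)=0\quad\text{and}\quad u\,f^\sharp(u)\in L^1(\R^n).
\end{equation}
For $\Phi(s)=s^p/p$, bounded weak solutions are continuous by De Giorgi's theory, which uses only the growth of the integrand.

We need two families of barriers. Let $g$ be nonincreasing and $C^1$, with $\Phi'(-g')$ Lipschitz. If $h_K(e)=1$, choose $k\in K$ with $k\cdot e=1$. The field $z=-\Phi'(-g')k$ shows that
\begin{equation}\label{planar}
\cL\psi=\left(\Phi'(-g')\right)'(x\cdot e)\quad\text{for }\psi(x)=g(x\cdot e).
\end{equation}
With $\varrho=\|x-c\|_K>0$, the field $z=-\Phi'(-g')(x-c)/\varrho$ shows that
\begin{equation}\label{radial}
\cL\psi=\varrho^{1-n}\left(\varrho^{n-1}\Phi'(-g')\right)'\quad\text{for }\psi(x)=g(\varrho).
\end{equation}

\begin{lem}\label{comp}
Let $O$ be bounded and open, and let $v,\psi\in C(\cl O)$ satisfy $v\le\psi$ on $\partial O$. If $\cL v\le b_1$, $\cL\psi\ge b_2$, and $b_1<b_2$ in $O\cap\{v>\psi\}$, then $v\le\psi$ in $O$.
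\end{lem}

\begin{proof}
Let $\phi=(v-\psi-\ee)^+$ with $\ee>0$. Apply \eqref{weak} to $v$ with $-\phi$ and to $\psi$ with $\phi$. On $\{\phi>0\}$ the two gradients are exchanged, so the left-hand sides add up to $0$. Hence $\int(b_2-b_1)\phi\le0$, and $\phi=0$.
\end{proof}

\begin{lem}\label{lip}
Let $B=c+rK$ and $a_K=\max\{h_K(-e):h_K(e)=1\}$. Suppose that $v\in C(B)$, $v\le t$ on $\partial B$, and $\cL v\le C_0$ in $\inte B\cap\{v>t\}$, where $C_0\ge0$. If $\Phi'(L)\ge(C_0+1)(1+a_K)r$, then
$$v(x)\le t+L\left(r-\|x-c\|_K\right)\quad\text{for }x\in B.$$
\end{lem}

\begin{proof}
Define $g$ on $[-a_Kr,r]$ by $g(r)=0$ and $\Phi'(-g'(s))=(C_0+1)(s+a_Kr)$. If $h_K(e)=1$, then \eqref{planar} and Lemma~\ref{comp} give
$$v(x)\le t+g((x-c)\cdot e)\le t+L(r-(x-c)\cdot e).$$
Now minimize over $e$.
\end{proof}

\begin{lem}\label{derrick}
If $u$ is a solution in $\R^n$, then $nE(u)=\int uf(u)+n\int F(u)$.
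\end{lem}

\begin{proof}
Use \eqref{weak} with $\phi=\ee(u-\tau)^+$ for both signs of $\ee$, and let $\ee\to0$ and then $\tau\to0+$. This gives $\int H_u\Phi'(H_u)=\int uf(u)$.

Next let $X(x)=\eta(x/\ell)x$, where $\eta\in C_c^\infty(\R^n)$ equals $1$ on the unit ball, and let $u_\ee(x)=u(x+\ee X(x))$. Since $DX$ is bounded independently of $\ell$, a change of variables and \eqref{Phi} give
$$E(u_\ee)-E(u)\le\ee\int_{\|x\|\le\ell/2}\left(H_u\Phi'(H_u)-n\Phi(H_u)\right)+C|\ee|\int_{\|x\|>\ell/2}\Phi(H_u)+o(\ee).$$
By \eqref{weak}, the left-hand side is at least
$$\int f(u)(u_\ee-u)=-\ee\int F(u)\,\dv X+o(\ee).$$
Let $\ee\to0$ from both sides and then $\ell\to\infty$, to obtain $\int H_u\Phi'(H_u)-nE(u)=-n\int F(u)$.
\end{proof}

\section{A first-order P\'olya-Szeg\H{o} inequality for smooth bodies}\label{Smooth}

In this section $K$ is of class $C^\infty_+$, that is, $h_K$ is smooth away from $o$ and $D^2h_K(\xi)$ has rank $n-1$ there. We also assume that $\Phi$ is smooth with $\Phi''>0$. Let $W=RK$.

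For $v\in C^1(W)$, let $O=\{y\in\inte W:\nabla v(y)\neq o\}$. For $y\in O$, let $N(y)=\nabla h_K(-\nabla v(y))$. This is the point of $\partial K$ with outer normal $-\nabla v(y)$, so $-\nabla v\cdot N=H_v$. We call $v$ \emph{admissible} if $v\ge0$, $v=0$ on $\partial W$, $v\in C^2(O)$, and the function
\begin{equation}\label{defb}
b=\dv\left(\Phi'(H_v)N\right)=\Phi'(H_v)\,\kappa-\Phi''(H_v)\,N\cdot(D^2v\,N),\qquad\kappa=\dv N,
\end{equation}
is bounded on $O$. Thus $b=\cL v$ on $O$, and $\kappa$ is the anisotropic mean curvature of the level sets. Fix an admissible $v$.

For $y\in O$, the sets $y-rN(y)+rK$ increase with $r$. Let $\rho(y)$ be the largest $r\ge0$ for which this set lies in $W$ and $v\ge v(y)$ on it. The function $\rho$ is upper semicontinuous. Define
$$J(y,r)=\det(I-rDN(y)),\qquad m(y)=\int_0^{\rho(y)}J(y,r)\,dr,\qquad D=n-1-n\kappa m.$$

\begin{lem}\label{rays}
We have $J(y,r)\ge(1-r/\rho(y))^{n-1}$ for $0\le r<\rho(y)$, and $D\ge0$. Moreover, there is a $C=C(n)$ such that for $0<\ee<1$,
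\begin{equation}\label{excess}
0\le m-\rho/n\le C\left(\ee m+\ee^{-n}\rho D\right).
\end{equation}
\end{lem}

\begin{proof}
We may assume that $\rho=\rho(y)>0$. Let $\xi=-\nabla v(y)$, $A=D^2h_K(\xi)$, and $Q=-D^2v(y)$. Then $DN=AQ$ has the same eigenvalues as $A^{1/2}QA^{1/2}$. They are real, and we call them $0,\kappa_1,\dots,\kappa_{n-1}$. The function $\eta\mapsto v(y-\rho N(y)+\rho\nabla h_K(\eta))$ has a minimum at $\xi$. Since $\xi\cdot D^3h_K(\xi)=-A$ by homogeneity, its Hessian there is $\rho A-\rho^2AQA$. Therefore $\kappa_i\le1/\rho$ for each $i$.

By scaling, take $\rho=1$, and put $\theta=\kappa/(n-1)\le1$. As $J=\prod_i(1-r\kappa_i)$, the arithmetic-geometric mean inequality gives
$$(1-r)^{n-1}\le J\le(1-\theta r)^{n-1}\quad\text{for }0\le r\le1.$$
Hence $m\ge1/n$. If $\theta>0$, integration gives $m\le1$ and $D\ge(n-1)(1-\theta)^n$. If $\theta\le0$, then $D=(n-1)(1+n|\theta|m)$. So $D\ge0$ in all cases.

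If $\theta\ge1-\ee$, then $m-1/n\le(n-1)\ee\le n^2\ee m$. If $0<\theta<1-\ee$, then $m\le\ee^{-n}D$. If $-1\le\theta\le0$, then $m\le2^{n-1}\le2^{n-1}D$. If $\theta<-1$, then $m\le D$. This proves \eqref{excess}.
\end{proof}

For $x\in\inte W$ and $0\le r\le\delta(x)=R-\|x\|_K$, define the \emph{erosion}
$$U(x,r)=\min\{v(y):y\in x+rK\}.$$
It is Lipschitz, and it decreases in $r$ from $v(x)$ to $0$. A point where the minimum is attained is called a \emph{foot} of $(x,r)$. If $r<\delta(x)$ and a foot $y$ is not a critical point of $v$, then $y=x+rN(y)$ and $r\le\rho(y)$. Let $\lambda=-\partial_rU$, and let $S$ be the set of $(x,r)$ with $0<r<\delta(x)$ at which $\lambda$ exists and is positive.

\begin{lem}\label{feet}
\noindent{\rm(i)} If $0<r<\delta(x)$ and $\lambda(x,r)$ exists, it equals $H_v(y)$ for each foot $y$ of $(x,r)$.

\noindent{\rm(ii)} Let $0<r_0\le\delta(x)$, let $y_0$ be a foot of $(x,r_0)$, and let $y_r$ be a foot of $(x,r)$ for $r<r_0$. Then $\limsup_{r\to r_0-}H_v(y_r)\le H_v(y_0)$.

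\noindent{\rm(iii)} Almost every $(x,r)\in S$ has a unique foot $y(x,r)$, and for Borel $\chi\ge0$,
\begin{equation}\label{change}
\int_S\chi(y(x,r),r)\,dx\,dr=\int_O\int_0^{\rho(y)}\chi(y,r)J(y,r)\,dr\,dy.
\end{equation}
\end{lem}

\begin{proof}
(i) Write $y=x+rk$ with $k\in K$. The function $s\mapsto v(x+sk)$ touches $U(x,\cdot)$ from above at $r$, and its derivative there is $-H_v(y)$.

(ii) Write $y_0=x+r_0k$. Then
$$U(x,r)\le v(x+rk)\le U(x,r_0)+(r_0-r)\left(H_v(y_0)+o(1)\right).$$
If $y_r$ is not critical, the uniform continuity of $\nabla v$ gives
$$U(x,r_0)\le v(x+r_0N(y_r))=U(x,r)-(r_0-r)\left(H_v(y_r)+o(1)\right).$$
Add the two inequalities.

(iii) The map $\Lambda(y,r)=(y-rN(y),r)$ is $C^1$ on $O\times(0,\infty)$, with Jacobian $J$. Let $Z=\{(y,r):y\in O,\ 0<r<\rho(y)\}$. By (i), $\Lambda(Z)\subset S$ up to a null set. The image of the graph of $\rho$ is also null.

Let $(x,r)\in S$ lie outside this image, and let $y$ be a foot. By (i), no foot is critical, so $(y,r)\in Z$. By the strict convexity of $K$, any other foot would be interior to $y-\rho(y)N(y)+\rho(y)K$. It would then be a local minimum of $v$, hence critical. So $(x,r)$ has exactly one preimage in $Z$, and \eqref{change} is the area formula.
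\end{proof}

Substituting $t=U(x,r)$ and using Lemma~\ref{feet}, we see that for bounded Borel $\phi$,
\begin{equation}\label{subgraph}
\int_W\int_0^{v(x)}\phi(x,t)\,dt\,dx=\int_OH_v(y)\int_0^{\rho(y)}\phi(y-rN(y),v(y))\,J(y,r)\,dr\,dy.
\end{equation}

\begin{lem}\label{oned}
For almost all $x\in W$,
\begin{equation}\label{modica}
\Psi(H_v(x))+\int_0^{\delta(x)}\lambda\left(b(y)-\Phi'(\lambda)\kappa(y)\right)dr\le\Psi\left(H_v(Rx/\|x\|_K)\right),
\end{equation}
where $y=y(x,r)$ and the integrand is taken to be $0$ when $\lambda=0$.
\end{lem}

\begin{proof}
Since $\kappa^+m\le1$ by Lemma~\ref{rays}, \eqref{change} shows that the negative part of the integrand is integrable over $S$. Fix $x\neq o$ for which it is integrable in $r$ and the foot is unique for almost all $r$ with $(x,r)\in S$.

Let $I$ be the set of $r\in(0,\delta(x))$ for which no foot is critical. A limit of feet is a foot, so $I$ is open. By Lemma~\ref{feet}(i), $\lambda=0$ almost everywhere outside $I$.

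As $r$ ranges over a compact subinterval of $I$, the feet stay in a compact subset of $O$. At each such $r$, the function $U(x,\cdot)$ is touched from above by $s\mapsto v(x+sN(y))$, whose second derivative at $r$ is $N\cdot(D^2v\,N)(y)$. Hence $U(x,\cdot)$ is semiconcave on the subinterval. So $\lambda+Cr$ is nondecreasing there, and $\partial_r\lambda\ge-N\cdot(D^2v\,N)$ almost everywhere.

It follows that $\Psi(\lambda)+Cr$ is also nondecreasing, for a larger $C$. Since $\Psi'(s)=s\Phi''(s)$, \eqref{defb} yields
$$\Psi(\lambda(x,r_1))+\int_{r_1}^{r_2}\lambda\left(b-\Phi'(\lambda)\kappa\right)dr\le\Psi(\lambda(x,r_2))$$
for almost all $r_1<r_2$ in the same component of $I$.

Let $r_1$ and $r_2$ tend to the endpoints of the component. If the right endpoint is less than $\delta(x)$, it has a critical foot, so $\lambda(x,r_2)\to0$ by Lemma~\ref{feet}(ii). If it equals $\delta(x)$, then $Rx/\|x\|_K$ is a foot there, so $\limsup\lambda(x,r_2)\le H_v(Rx/\|x\|_K)$. If $\nabla v(x)\neq o$, one component has left endpoint $0$, and on it $\lambda(x,r_1)\to H_v(x)$. At all other left endpoints we use $\Psi\ge0$. Summing over the components gives \eqref{modica}.
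\end{proof}

Define the remainder and the boundary term by
$$\cD(v)=\int_OH_v\Phi'(H_v)\,D\,dy\ge0,\qquad\Gamma(v)=\int_{\partial W}\Psi(H_v)\,x\cdot\nu\,d\cH^{n-1}.$$

\begin{thm}\label{firstorder}
If $v$ is admissible, then
\begin{equation}\label{main}
\cD(v)+n\int_Ob\,mH_v\,dy\le\int_W\left(n\Phi(H_v)-H_v\Phi'(H_v)\right)dx+\Gamma(v).
\end{equation}
If $b\ge g(v)$ on $O$, where $g$ is continuous and $G(t)=\int_0^tg$, then
\begin{equation}\label{super}
\int_Ob\,mH_v\,dy\ge\int_WG(v)\,dx.
\end{equation}
\end{thm}

\begin{proof}
Integrate \eqref{modica} over $W$ and multiply by $n$. In polar coordinates the right-hand side becomes $\Gamma(v)$. By \eqref{change}, the left-hand side becomes
$$n\int_W\Psi(H_v)\,dx+n\int_Ob\,mH_v\,dy-\int_OH_v\Phi'(H_v)(n-1-D)\,dy.$$
This gives \eqref{main}. For \eqref{super}, use \eqref{subgraph} with $\phi(x,t)=g(t)$.
\end{proof}

The name of this section comes from the following interpretation, on which no proof depends. Moving the boundary of each superlevel set with normal speed $nm\,h_K(\nu)-x\cdot\nu$ preserves its volume to first order. Together with Pohozaev's identity, \eqref{main} says that this deformation lowers the energy at rate at least $\cD(v)$.

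\section{Approximation by smooth bodies}\label{Approx}

From now on $K$ is arbitrary, $\Phi$ is as in Section~\ref{Prelim}, and $u\not\equiv0$ is a solution in $\Omega$.

Choose bodies $K_j\supset K$ of class $C^\infty_+$ that converge to $K$; see \cite[Section~3.4]{Sch}. Choose smooth functions $\Phi_j$ such that $\Phi_j(0)=\Phi_j'(0)=0$, each $\Phi_j''$ lies between two positive constants, and $\Phi_j'\to\Phi'$ locally uniformly. A subscript $j$ indicates an object formed with $K_j$ and $\Phi_j$, and $H_j$ abbreviates $h_{-K_j}(\nabla v_j)$.

Extend $f$ by $f(0)$ to negative arguments, and define
$$\beta(x,s)=\max\{f(t):\min\{s,u(x)\}\le t\le u(x)\}+e^{-\|x\|}(u(x)-s).$$
This function is continuous, $\beta(x,s)+e^{-\|x\|}s$ is nonincreasing in $s$, and
\begin{equation}\label{beta}
\beta(x,u(x))=f(u(x)),\qquad\beta(x,s)\ge f(s)\quad\text{for }s\le u(x).
\end{equation}
With $\zeta(x)=f^\sharp(u(x))+e^{-\|x\|}u(x)$, we have $\beta\le\zeta$ for $s\ge0$ and $|\beta|\le\zeta$ for $0\le s\le u(x)$.

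Fix $R\ge1$ and $\sigma\ge0$, and let $W=RK$ and $W_j=RK_j$. Let $\cA$ be the class of nonnegative continuous functions in $W^{1,1}(\R^n)$ of finite energy that vanish outside $W$, and put
$$P(\psi)=E(\psi)-\int\int_0^{\psi(x)}(\beta(x,s)-\sigma)\,ds\,dx.$$
Let $\beta_j$ be a mollification of $\beta-\sigma$ at scale $1/j$, and form $P_j$ in the same way from $E_j$ and $\beta_j$. The functional $P_j$ is convex and coercive on the nonnegative functions in $W_0^{1,2}(\inte W_j)$. Let $v_j$ be its minimizer in this class, extended by zero, and let $b_j(x)=\beta_j(x,v_j(x))$.

\begin{lem}\label{limit}
Each $v_j$ is admissible for $K_j$, $\Phi_j$, and $W_j$, and the function \eqref{defb} equals $b_j$. A subsequence converges uniformly to a minimizer $v$ of $P$ in $\cA$. Along it, $E_j(v_j)\to E(v)$ and $\int\|\nabla v_j\|$ is bounded. Moreover,
\begin{equation}\label{vi}
\cL v\ge\beta(\cdot,v)-\sigma\ \text{ in }\inte W,\qquad\cL v\le\beta(\cdot,v)-\sigma\ \text{ in }\{v>0\}.
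\end{equation}
\end{lem}

\begin{proof}
All constants may depend on $R$ and $\sigma$. There is a $w_0>0$ such that $\beta_j(x,s)+w_0s$ is nonincreasing in $s$ for $x$ within distance $1$ of $W_j$. So $\beta_j<0$ there for large $s$, uniformly in $j$, and truncation shows that the $v_j$ are uniformly bounded. Hence $|b_j|\le C$.

\emph{Regularity.} Let $a_j=\nabla(\Phi_j\circ h_{-K_j})$. This map is Lipschitz, strongly monotone, and smooth away from $o$. For $\phi\in C_c^\infty(\inte W_j)$, minimality gives
$$E_j(v_j+\ee\phi)\ge E_j((v_j+\ee\phi)^+)\ge E_j(v_j)-C|\ee|\int|\phi|.$$
Thus $\dv a_j(\nabla v_j)$ is bounded, and $v_j\in C^1(W_j)$ by \cite[Theorem~1]{Lie}. At an interior point with $\nabla v_j\neq o$ we have $v_j>0$, so $-\dv a_j(\nabla v_j)=b_j$ nearby. As $b_j$ is Lipschitz, difference quotients and Schauder theory \cite{GT} show that $v_j$ is $C^2$ there. So $v_j$ is admissible.

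Minimality and the convexity of $E_j$ also give $\cL_jv_j\ge b_j$ in $\inte W_j$ and $\cL_jv_j\le b_j$ in $\{v_j>0\}$.

\emph{Equicontinuity.} By Lemma~\ref{lip}, $v_j(x)\le C(R-\|x\|_{K_j})^+$ for large $j$. So if $0<\|y\|\le1$, the translate $\tilde v=v_j(\cdot+y)$ is at most $C\|y\|$ outside $\inte W_j$. Let $\omega$ be a common modulus of continuity for the $\beta_j$ on the bounded range involved, and put $\eta=(C+1)\|y\|+\omega(\|y\|)/w_0$. The set $\{\tilde v>v_j+\eta\}$ lies in $\inte W_j$, and on it
$$\beta_j(x+y,\tilde v)\le\beta_j(x,v_j)+\omega(\|y\|)-w_0\eta<b_j(x).$$
By Lemma~\ref{comp}, $\tilde v\le v_j+\eta$. Hence a subsequence converges uniformly to a continuous $v\ge0$ that vanishes outside $W$.

\emph{Energies.} The numbers $E_j(v_j)$ are bounded, since $P_j(v_j)\le0$. Let $\Phi^{s_0}$ equal $\Phi$ on $[0,s_0]$ and follow its tangent beyond $s_0$. Then $\Phi_j(s)\ge\Phi^{s_0}(s)-o(1)(1+s)$ as $j\to\infty$, and $h_{-K_j}\ge H$. Since $\Phi'(s_0)$ can be made arbitrarily large, the gradients $\nabla v_j$ are bounded and equi-integrable in $L^1$. They converge weakly to $\nabla v$, and letting $j\to\infty$ and then $s_0\to\infty$ gives $E(v)\le\liminf E_j(v_j)$. So $v\in\cA$.

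Let $\psi\in\cA$. Contracting its support by a dilation and then mollifying, we obtain nonnegative $\psi_i\in C_c^\infty(\inte W)$ with $\limsup P(\psi_i)\le P(\psi)$, by \eqref{Phi} and Jensen's inequality. Since $P_j(v_j)\le P_j(\psi_i)\to P(\psi_i)$, we have $\limsup P_j(v_j)\le P(\psi)$. Therefore $v$ minimizes $P$, and the choice $\psi=v$ shows that $E_j(v_j)\to E(v)$. Finally, \eqref{vi} follows from minimality and convexity.
\end{proof}

\begin{prop}\label{approx}
After passing to a subsequence of $(K_j,\Phi_j)$, there are admissible functions $v_j$, defined on dilates of $K_j$ and extended by zero, such that $v_j\to u$ uniformly on $\R^n$ and $\cD_j(v_j)\to0$.
\end{prop}

\begin{proof}
\emph{The case $\Omega=\inte K$.} Take $R=1$ and $\sigma=0$. As $\beta$ is strictly decreasing in $s$, Lemma~\ref{comp}, \eqref{beta}, and \eqref{vi} give both $v\le u$ and $u\le v$. Hence $\ee_j=\max_{W_j}|b_j-f(v_j)|\to0$.

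If $X$ is a smooth vector field with compact support in $\inte W_j$, then $v_j(x+\ee X(x))$ competes with $v_j$. Differentiating at $\ee=0$, we get
$$\int\left(a_j(\nabla v_j)\cdot(DX^T\nabla v_j)-\Phi_j(H_j)\,\dv X\right)=\int b_j\,X\cdot\nabla v_j.$$
Take $X=\eta(\|x\|_{K_j})x$, and let the cutoff $\eta$ increase to $1$ on $[0,1)$. Since $v_j\in C^1(W_j)$ and $\nabla v_j=-H_j\nabla\|x\|_{K_j}$ on $\partial W_j$, we arrive at Pohozaev's identity
$$\int\left(n\Phi_j(H_j)-H_j\Phi_j'(H_j)\right)+\Gamma_j(v_j)=-\int b_j\,x\cdot\nabla v_j.$$
Also $n\int F(v_j)=-\int f(v_j)\,x\cdot\nabla v_j$. Theorem~\ref{firstorder} with $g=f-\ee_j$ now yields
$$\cD_j(v_j)\le\int(f(v_j)-b_j)\,x\cdot\nabla v_j+n\ee_j\int v_j\to0.$$

\emph{The case $\Omega=\R^n$.} Let $\tau>0$. Choose $\sigma>0$ so small that
$$\sigma<\tau e^{-\|x\|}\ \text{ on }\{u\ge\tau\}\quad\text{and}\quad\sigma\int(u-\tau)^+\le\tau.$$
Since $f(0)=0$, there is an $R_0\ge1$ such that $u<\tau$ and $\zeta\le\sigma/4$ wherever $\|x\|_K\ge R_0$. Choose $R>R_0$ with
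\begin{equation}\label{bigR}
\int_0^{R-R_0}(\Phi')^{-1}(\sigma s/4)\,ds>\max u,
\end{equation}
and apply Lemma~\ref{limit}. Where $v>u$ we have $\beta(x,v)-\sigma<f(u)$, and where $v<u-\tau$ we have $\beta(x,v)-\sigma>f(u)$. So Lemma~\ref{comp} gives
\begin{equation}\label{sandwich}
(u-\tau)^+\le v\le u.
\end{equation}

We claim that $\Gamma_j(v_j)=0$ for large $j$. Let $h_{K_j}(e)=1$, and define $g$ on $[R_0,R]$ by $g(R)=0$ and $\Phi_j'(-g'(s))=\sigma(R-s)/4$. For large $j$, we have $g(R_0)>\max v_j$ by \eqref{bigR} and \eqref{sandwich}, and $b_j\le-\sigma/2$ on $W_j\cap\{x\cdot e\ge R_0\}$. By \eqref{planar} and Lemma~\ref{comp}, $0\le v_j\le g(x\cdot e)$ on this set. As $g'(R)=0$, the gradient of $v_j$ vanishes at the point of $\partial W_j$ with outer normal $e$. This proves the claim.

By \eqref{beta} and \eqref{sandwich}, $b_j\ge f(v_j)-\sigma-\ee_j$ on $W_j$, where $\ee_j\to0$. Comparing $v_j$ with $(1+\ee)v_j$ gives $\int H_j\Phi_j'(H_j)=\int b_jv_j$. Hence Theorem~\ref{firstorder} and Lemma~\ref{limit} imply that
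\begin{equation}\label{limD}
\limsup_{j\to\infty}\cD_j(v_j)\le nE(v)-\int\beta(x,v)v-n\int F(v)+(n+1)\sigma\int v.
\end{equation}

Now let $\tau\to0$, so that $v\to u$ uniformly. By \eqref{tail}, $u\zeta$ is integrable. Dominated convergence gives $\int\beta(x,v)v\to\int uf(u)$ and $\int F(v)\to\int F(u)$. The inequality $P(v)\le P((u-\tau)^+)$ and \eqref{sandwich} give
$$E(v)+\sigma\int v\le E(u)+\tau+\int\min\{u,\tau\}\,\zeta=E(u)+o(1).$$
Since $E$ is lower semicontinuous, $E(v)\to E(u)$ and $\sigma\int v\to0$. By Lemma~\ref{derrick}, the right-hand side of \eqref{limD} tends to $0$. A diagonal sequence has the required properties.
\end{proof}

\section{The shape of the superlevel sets}\label{Shape}

The following lemma takes the place of the equality case in the Heintze-Karcher inequality. It involves no regularity of either $A$ or $K$.

\begin{lem}\label{cones}
Let $A\subset\R^n$ be bounded and open. Let $\pi$ be a finite Borel measure concentrated on triples $(c,\omega,\rho)\in\R^n\times\partial K\times(0,\infty)$ such that
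$$c+\rho\,\inte K\subset A\quad\text{and}\quad c+\rho\omega\notin A.$$
Suppose that for all bounded Borel $\phi$,
\begin{equation}\label{conical}
\int_A\phi(x)\,dx=\int\int_0^1\phi(c+s\rho\omega)\,ns^{n-1}\,ds\,d\pi(c,\omega,\rho).
\end{equation}
Then each component of $A$ is an open $K$-ball.
\end{lem}

\begin{proof}
Assume that $A\neq\emptyset$, and let $d(x)=\sup\{r>0:x+r\,\inte K\subset A\}$, with $d=0$ outside $A$. This function is continuous. For the triples in question,
\begin{equation}\label{dist}
d(c+s\rho\omega)=(1-s)\rho\quad\text{for }0\le s\le1.
\end{equation}
In particular, $\rho=d(c)\le\rho_1=\max d$. By \eqref{conical} and \eqref{dist},
$$|\{d>r\}|=\int\left((1-r/\rho)^+\right)^nd\pi\quad\text{for }r>0.$$

Let $c_1,\dots,c_k$ be distinct points where $d=\rho_1$. For $r$ slightly less than $\rho_1$, the sets $c_i+(\rho_1-r)\,\inte K$ are disjoint subsets of $\{d>r\}$. Therefore
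$$k|K|\rho_1^n\le\int\left(\frac{(1-r/\rho)^+}{1-r/\rho_1}\right)^nd\pi.$$
The integrand is at most $1$, and as $r\to\rho_1-$ it tends to $0$ unless $\rho=\rho_1$. So $k|K|\rho_1^n\le\pi(\{\rho=\rho_1\})$. It follows that $d$ has only finitely many maximum points. Taking $c_1,\dots,c_k$ to be all of them, we get
$$k|K|\rho_1^n\le\sum_{i=1}^k\pi(\{c=c_i\}).$$

The triples with $c=c_i$ contribute to the right-hand side of \eqref{conical} a measure $\mu_i$ that is carried by $c_i+\rho_1K$ and is at most Lebesgue measure. So $\pi(\{c=c_i\})\le|K|\rho_1^n$. Equality must hold for each $i$, and $\mu_i$ is Lebesgue measure on $c_i+\rho_1K$. By \eqref{dist}, $d(x)=\rho_1-\|x-c_i\|_K$ almost everywhere on this set, hence everywhere. Thus $d$ vanishes on its boundary, and $c_i+\rho_1\,\inte K$ is a component of $A$.

Remove these $k$ components from $A$, and remove the triples with $\rho=\rho_1$ from $\pi$. The remaining triples put no mass in the removed components, so the hypotheses still hold and the argument can be repeated. If the process does not end, the successive maxima of $d$ tend to $0$, since $|A|<\infty$. Every component contains some $K$-ball, so every component is eventually removed.
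\end{proof}

\begin{thm}\label{shape}
Let $K$ be any convex body with $o\in\inte K$, and let $u$ be a solution in $\inte K$ or in $\R^n$. For each $t>0$, every component of $\{u>t\}$ is an open $K$-ball.
\end{thm}

\begin{proof}
Take $v_j$ from Proposition~\ref{approx}, and form $O_j$, $N_j$, $\rho_j$, $m_j$, and $D_j$ as in Section~\ref{Smooth}. Fix $\tau>0$ and let $O_j^\tau=O_j\cap\{v_j>\tau\}$. For large $j$, the sets $\{v_j>\tau\}$ lie in a fixed bounded set. Hence $\rho_j\le C_\tau$ on $O_j^\tau$, and by \eqref{change} and \eqref{subgraph},
$$\int_{O_j^\tau}m_j\,dy\le C_\tau,\qquad\int_{O_j^\tau}m_jH_j\,dy=\int(v_j-\tau)^+\le C_\tau.$$
Let $s_0>0$. Use $m_j-\rho_j/n\le m_j$ where $H_j<s_0$, and \eqref{excess} elsewhere, to obtain
$$\int_{O_j^\tau}(m_j-\rho_j/n)H_j\,dy\le C_\tau\left(s_0+\ee+\frac{\cD_j(v_j)}{\ee^n\,\Phi_j'(s_0)}\right).$$
Since $s_0$ and $\ee$ are arbitrary and $\Phi'(s_0)>0$,
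\begin{equation}\label{small}
\lim_{j\to\infty}\int_{O_j^\tau}(m_j-\rho_j/n)H_j\,dy=0.
\end{equation}

Let $\pi_j$ be the image of the measure $n^{-1}\rho_jH_j\,dy$ on $O_j$ under the map
$$y\mapsto(c,\omega,\rho,t)=\left(y-\rho_j(y)N_j(y),\ N_j(y),\ \rho_j(y),\ v_j(y)\right).$$
For each $\tau>0$, the restrictions of the $\pi_j$ to $\{t>\tau\}$ have uniformly bounded masses and supports for large $j$. So a subsequence converges vaguely on $\{t>0\}$ to a measure $\pi$. As $v_j\to u$ uniformly and $K_j\to K$, each point in the support of $\pi$ satisfies
\begin{equation}\label{support}
\omega\in\partial K,\qquad u\ge t\ \text{ on }c+\rho K,\qquad u(c+\rho\omega)=t.
\end{equation}

Let $\phi\in C_c(\R^n\times(0,\infty))$. In \eqref{subgraph} for $v_j$, replace the Jacobian by its lower bound $(1-r/\rho_j)^{n-1}$ from Lemma~\ref{rays}. By \eqref{small}, the error tends to $0$. Substituting $r=(1-s)\rho_j$ and letting $j\to\infty$, we find that
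$$\int_0^\infty\int_{\{u>t\}}\phi(x,t)\,dx\,dt=\int\int_0^1\phi(c+s\rho\omega,t)\,ns^{n-1}\,ds\,d\pi.$$
In particular, the $t$-marginal of $\pi$ is $|\{u>t\}|\,dt$, and we may disintegrate $\pi=\int\pi_t\,dt$. Testing with a countable dense family of functions shows that for almost all $t$, \eqref{conical} holds with $A=\{u>t\}$ and the measure $\pi_t$.

A triple with $\rho=0$ would put mass at a point where $u=t$, so $\pi_t(\{\rho=0\})=0$. A function on $\R^n$ takes only countably many values at its local minima. For every other $t$, \eqref{support} implies that $c+\rho\,\inte K\subset\{u>t\}$. Lemma~\ref{cones} therefore proves the assertion for almost all $t$.

For arbitrary $t>0$, let $t_i$ decrease to $t$ through such levels. A component of $\{u>t\}$ is an increasing union of components of the sets $\{u>t_i\}$. A bounded increasing union of open $K$-balls is an open $K$-ball.
\end{proof}

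\section{Local and global symmetry}\label{Symmetry}

Let $\tau>0$. By Theorem~\ref{shape} and Lemma~\ref{lip}, there is an $L=L(\tau)$ such that whenever $t\ge\tau$ and $c+r\,\inte K$ is a component of $\{u>t\}$,
\begin{equation}\label{upper}
u(x)\le t+L\left(r-\|x-c\|_K\right)\quad\text{on this component}.
\end{equation}
If $x$ lies in the component and $y$ does not, the right-hand side is at most $t+L\|y-x\|_K$. Consequently, $\max\{u,\tau\}$ is Lipschitz.

Fix $x_0$ with $T=u(x_0)>0$. For $0<t<T$, let
$$B_t=c(t)+r(t)\,\inte K$$
be the component of $\{u>t\}$ containing $x_0$, and let $M(t)=\int_{B_t}f(u)\,dx$. We call $(B_t)$ the \emph{chain} through $x_0$. Since $B_t=\bigcup_{t'>t}B_{t'}$, the functions $c$, $r$, and $M$ are right-continuous. By \eqref{nest} and \eqref{upper},
\begin{equation}\label{chain}
\|c(t)-c(s)\|_K+(t-s)/L\le r(s)-r(t)\quad\text{for }\tau\le s<t<T.
\end{equation}
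So $c$ and $r$ are differentiable almost everywhere. Where $r'$ exists, we put $\lambda(t)=-1/r'(t)$, and $0<\lambda(t)\le L$ for $t>\tau$.

\begin{lem}\label{flux}
For almost all $t\in(0,T)$,
\begin{equation}\label{fluxid}
c'(t)=o\quad\text{and}\quad n|K|\,r(t)^{n-1}\,\Phi'(\lambda(t))=M(t).
\end{equation}
In particular, $M>0$ almost everywhere and $M\ge0$ everywhere.
\end{lem}

\begin{proof}
Let $w(x)=\sup\{t\in(0,T):x\in B_t\}$, with $\sup\emptyset=0$. Then $w\le u$, $\{w>t\}=B_t$, and $w=u=t$ on $\partial B_t$. By \eqref{upper}, $\max\{w,\tau\}$ is Lipschitz for each $\tau>0$.

Let $Y$ be the set of points where $0<w<T$ and $\nabla w$ exists and is nonzero. If $x\in Y$ and $t=w(x)$, then $x\in\partial B_t$ and $-\nabla w(x)$ is an outer normal to $B_t$ at $x$. Hence $u=w$ on $Y$, and $\nabla u=\nabla w$ almost everywhere on $Y$. Write $x=c(t)+r(t)\omega$, and differentiate the identity $w(c(t')+r(t')\omega)=t'$ at $t'=t$. Since $-\nabla w\cdot\omega=H_w$, this gives
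\begin{equation}\label{slope}
H_u=\lambda(w)\left(1-c'(w)\cdot\nabla w\right)\quad\text{almost everywhere on }Y.
\end{equation}
Here we used that the preimage in $Y$ of a null set of levels is null. We shall also use that
\begin{equation}\label{divfree}
\int_Y\eta(w)\cdot\nabla w\,dx=0
\end{equation}
for each bounded Borel $\eta:[0,T]\to\R^n$ vanishing near $0$. This holds because the integrand is the divergence of a Lipschitz field with compact support.

Let $\theta:[0,T]\to\R^n$ be Lipschitz and vanish near $0$. For small $|\ee|$, the map $S_\ee(x)=x+\ee\theta(w(x))$ is bi-Lipschitz and is the identity outside a compact subset of $\{u>0\}$. Put $u_\ee=u\circ S_\ee^{-1}$ and $q=\theta'(w)\cdot\nabla w$. Almost everywhere on $Y$, the Jacobian of $S_\ee$ is $1+\ee q$ and $\nabla u_\ee\circ S_\ee=\nabla u/(1+\ee q)$. Almost everywhere else, $DS_\ee=I$. Therefore
$$E(u_\ee)-E(u)=-\ee\int_Y\Psi(H_u)\,q\,dx+o(\ee).$$
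As $|u_\ee-u|\le C|\ee|$, we also have, by \eqref{divfree},
$$\int f(u)(u_\ee-u)=\int(F(u_\ee)-F(u))+o(\ee)=\ee\int_YF(w)\,q\,dx+o(\ee)=o(\ee).$$
So \eqref{weak}, for both signs of $\ee$, gives $\int_Y\Psi(H_u)\,q\,dx=0$.

Choose $\theta'=c'$ on $\{t>1/k:|r'(t)|\le k\}$ and $\theta'=o$ elsewhere; this is bounded by \eqref{chain}. Then \eqref{slope} and \eqref{divfree} yield
$$\int_{Y\cap\{q\neq0\}}\left(\Psi(\lambda(w)(1-q))-\Psi(\lambda(w))\right)q\,dx=0.$$
The integrand is negative, because $\Psi$ is strictly increasing. Hence $q=0$ almost everywhere. Letting $k\to\infty$ and using the coarea formula, we see that for almost all $t$, $c'(t)\cdot\nu=0$ almost everywhere on $\partial B_t$. So $c'(t)=o$, and $H_u=\lambda(w)$ almost everywhere on $Y$.

Now let $\theta$ be a real Lipschitz function vanishing near $0$, and use \eqref{weak} with $\phi=\ee\theta(w)$. Letting $\ee\to0$ from both sides gives
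$$\int_Y\theta'(w)H_u\Phi'(H_u)\,dx=\int f(u)\theta(w)\,dx=\int_0^T\theta'(t)M(t)\,dt.$$
By the coarea formula and $\int_{\partial B_t}h_K(\nu)\,d\cH^{n-1}=n|K|r(t)^{n-1}$, the left-hand side equals $\int_0^T\theta'(t)\,n|K|r(t)^{n-1}\Phi'(\lambda(t))\,dt$. This proves \eqref{fluxid}. The last assertion follows from the right-continuity of $M$.
\end{proof}

A level $t$ at which \eqref{fluxid} holds will be called \emph{regular}. The centers might still move on a null set of levels. The next lemma rules this out wherever $M>0$.

\begin{lem}\label{nojump}
The set $I=\{t\in(0,T):M(t)>0\}$ is open, and $r$ is locally Lipschitz on $I$. On each component of $I$, the center $c$ is constant, $r$ is $C^1$, and \eqref{fluxid} holds everywhere.
\end{lem}

\begin{proof}
We first prove the following claim. Given $\lambda_0,r_0>0$, there is a $\gamma_0>0$ such that if $t$ is regular, $\lambda(t)\ge\lambda_0$, and $r(t)\ge r_0$, then
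\begin{equation}\label{claim}
r(s)-r(t)\le4(t-s)/\lambda_0\quad\text{whenever }s>0\text{ and }0<t-s\le\lambda_0\gamma_0/4.
\end{equation}

Let $C_0>f^\sharp(\max u)$ and $\varrho_1=r(t)/2$. Define $g$ for $\varrho\ge\varrho_1$ near $\varrho_1$ by
$$g(\varrho_1)=t,\qquad g'(\varrho_1)=-\lambda_0/2,\qquad\left(\varrho^{n-1}\Phi'(-g')\right)'=-C_0\varrho^{n-1}.$$
There is a $\gamma_0\le r_0/2$, depending only on $\lambda_0$, $r_0$, $C_0$, $\Phi$, and $n$, such that $g'\le-\lambda_0/4$ on $[\varrho_1,\varrho_1+\gamma_0]$. Suppose that \eqref{claim} fails for some $s$. Put $\Delta=r(s)-r(t)$ and $\gamma=\min\{\Delta,\gamma_0\}$. Then $t-s\le\lambda_0\gamma/4$, so $g(\varrho_1+\gamma)\le s$.

Choose $\omega\in\partial K$ such that $c(s)-c(t)$ is a nonnegative multiple of $\omega$, and put $c_*=c(t)+\varrho_1\omega$. Then $c_*+\varrho_1K\subset\cl B_t$. The vector $c_*-c(s)$ lies on the segment from $c(t)-c(s)$ to $\varrho_1\omega$, so $\|c_*-c(s)\|_K\le\max\{\Delta,\varrho_1\}$. Since $\gamma\le\min\{\Delta,\varrho_1\}$, \eqref{nest} gives $c_*+(\varrho_1+\gamma)K\subset\cl B_s$.

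Thus $u(x)\ge g(\|x-c_*\|_K)$ on the boundary of the $K$-annulus $\{\varrho_1<\|x-c_*\|_K<\varrho_1+\gamma\}$. By \eqref{radial} and Lemma~\ref{comp}, the same holds inside it. For $t'<t$, the point $x'=c(t')+r(t')\omega$ has $u(x')=t'$. As $c'(t)=o$,
$$\|x'-c_*\|_K=\varrho_1+(t-t')/\lambda(t)+o(t-t').$$
Hence
$$t'\ge t-\frac{\lambda_0(t-t')}{2\lambda(t)}-o(t-t')\quad\text{as }t'\to t-.$$
This contradicts $\lambda(t)\ge\lambda_0$ and proves the claim.

Let $t_0\in I$. By right-continuity and \eqref{fluxid}, the claim applies with fixed $\lambda_0$ and $r_0$ to all regular $t$ slightly larger than $t_0$. So $r$ is continuous at $t_0$, and then so is $M$. Hence $I$ is open, and the claim applies with fixed constants to all regular $t$ near $t_0$. It follows that $r$ is Lipschitz near $t_0$, and by \eqref{chain} so is $c$. The remaining assertions now follow from \eqref{fluxid} and the continuity of $M$ on $I$.
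\end{proof}

If $(t_1,t_2)$ is a component of $I$, the sets $\partial B_t$ with $t_1<t<t_2$ fill a $K$-annulus. On it, $u(x)=\varphi(\|x-c\|_K)$, where $\varphi$ is the inverse of $r$.

\begin{thm}\label{local}
Let $K$ be any convex body with $o\in\inte K$, and let $u$ be a solution in $\inte K$ or in $\R^n$. There are countably many $K$-annuli, outside which $\nabla u=o$ almost everywhere, and on each of which $u(x)=\varphi(\|x-c\|_K)$. Here $c$ is the center of the annulus and $\varphi$ is a $C^1$ function with $\varphi'<0$.
\end{thm}

\begin{proof}
Take the chains through a countable dense subset of $\{u>0\}$, and the $K$-annuli they provide. Suppose that $t=u(x)>0$ and that $\nabla u(x)$ exists and is nonzero. Then $x$ is a boundary point of a component of $\{u>t\}$, and this component belongs to one of the chains. So $x$ lies in one of the annuli unless $M(t)=0$ for that chain. By Lemma~\ref{flux}, the exceptional levels form a null set. On its preimage, as on $\{u=0\}$, we have $\nabla u=o$ almost everywhere.
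\end{proof}

\begin{thm}\label{global}
Let $K$ be any convex body with $o\in\inte K$, and let $u$ be a solution in $\Omega=\inte K$ or $\Omega=\R^n$. Suppose that $f\ge0$, or that for each zero $t_0\in(0,\max u)$ of $f$ there is a $C$ with
\begin{equation}\label{Z}
f(t)\le C\,\Phi'(t_0-t)\quad\text{for all }t<t_0\text{ near }t_0.
\end{equation}
Then each component of $\{u>0\}$ has the form $\{\|x-c\|_K<R\}$ with $0<R\le\infty$. On it, $u(x)=\varphi(\|x-c\|_K)$, where $\varphi\in C^1[0,R)$ is nonincreasing and
\begin{equation}\label{ode}
\varrho^{n-1}\Phi'(-\varphi'(\varrho))=\int_0^\varrho s^{n-1}f(\varphi(s))\,ds.
\end{equation}
In particular, if $u>0$ in $\Omega$, this representation holds throughout $\Omega$, and $c=o$ when $\Omega=\inte K$.
\end{thm}

Condition \eqref{Z} holds whenever $f$ is locally Lipschitz and $\Phi(s)=s^p/p$ with $1<p\le2$.

\begin{proof}
Let $x_0$ be a point where $u$ attains its maximum $T$ over the given component, and consider the chain through $x_0$. We show that $I=(0,T)$. Since $I$ is open and has full measure, it suffices to exclude a component $(t_1,t_0)$ of $I$ with $t_0<T$. Suppose there is one. Then $M(t_0)=0$.

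If $f\ge0$, then $M$ is nonincreasing, so $M=0$ on $(t_0,T)$. This contradicts Lemma~\ref{flux}. We therefore assume \eqref{Z}.

By \eqref{upper} and right-continuity, the values of $u$ on $B_{t_0}\setminus B_t$ tend uniformly to $t_0$ as $t\to t_0+$. If $f(t_0)>0$, then $M(t)=-\int_{B_{t_0}\setminus B_t}f(u)<0$ for $t$ slightly larger than $t_0$, which is impossible. So $f(t_0)\le0$.

Let $B=\bigcap_{t<t_0}B_t$. This is a $K$-ball, on which $u\ge t_0$. Let $B'\subset B$ be a component of $\{u>t_0\}$. We claim that $\int_{B'}f(u)=0$. If $B'=\inte B$, the integral is $M(t_0)=0$. Otherwise, the radius of the chain through a point of $B'$ jumps at $t_0$, and the claim follows from Lemmas~\ref{flux} and~\ref{nojump} for that chain. Hence
$$0\le\lim_{t\to t_0-}M(t)=\int_Bf(u)\,dx=f(t_0)\,|B\cap\{u=t_0\}|\le0.$$
Consequently, $M(t)=\int_{B_t\setminus B}f(u)$ for $t_1<t<t_0$, and $t<u<t_0$ on $B_t\setminus B$. As $M(t)>0$, we must have $f(t_0)=0$.

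For $t$ slightly less than $t_0$, \eqref{fluxid} and \eqref{Z} now give
$$n|K|\,r(t)^{n-1}\,\Phi'(\lambda(t))\le C\,\Phi'(t_0-t)\,|B_t\setminus B|.$$
Here $r(t)\ge r(t_0)>0$ and $|B_t\setminus B|\to0$. So $-r'(t)=1/\lambda(t)\ge1/(t_0-t)$ for $t$ near $t_0$. This is impossible, since $r$ is bounded near $t_0$. Thus $I=(0,T)$.

It follows that the $B_t$ have a common center $c$. Their union is the given component of $\{u>0\}$, and $u=T$ on their intersection. So $u=\varphi(\|x-c\|_K)$ there, and \eqref{fluxid} becomes \eqref{ode} wherever $\varphi<T$. If $u=T$ on an open set, then \eqref{weak} and $\Phi'(0)=0$ give $f(T)=0$. Hence \eqref{ode} holds for all $\varrho<R$, and it shows that $\varphi\in C^1[0,R)$.
\end{proof}

Some condition on $f$ is needed in Theorem~\ref{global}, for every $K$. The following example adapts a familiar Euclidean one; compare \cite{GNN,Bro}.

\begin{ex}\label{example}
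{\rm Let $\Phi(s)=s^2/2$, and let $x_i+aK$, $i=1,\dots,k$, be disjoint subsets of $K/2$. Define $u=0$ outside $K$, and on $K$ put
$$u(x)=1-\left((2\|x\|_K-1)^+\right)^3+\sum_{i=1}^k\left(\left(1-a^{-2}\|x-x_i\|_K^2\right)^+\right)^3.$$
Let $\varphi_1(\varrho)=1-(2\varrho-1)^3$ on $[1/2,1]$ and $\varphi_2(\varrho)=1+(1-\varrho^2/a^2)^3$ on $[0,a]$. The formula $f(\varphi_l)=-\varphi_l''-(n-1)\varphi_l'/\varrho$, $l=1,2$, defines a continuous function $f$ on $[0,2]$ with $f(1)=0$. The fields used for \eqref{radial} join up to form a Lipschitz field, so $u$ is a positive solution in $\inte K$. The $k$ bumps may be placed freely on the plateau $\{u=1\}$. \qed}
\end{ex}

\begin{cor}\label{sobolev}
Let $K$ be any convex body with $o\in\inte K$, and let $\Phi(s)=s^p/p$.

\noindent{\rm(i)} Let $1<p<n$ and $f(t)=t^{np/(n-p)-1}$. Every nonzero solution in $\R^n$ has the form
$$u(x)=\left(a+b\,\|x-c\|_K^{p/(p-1)}\right)^{-(n-p)/p}$$
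with $a,b>0$ and $c\in\R^n$. In this case \eqref{tail} is automatic.

\noindent{\rm(ii)} Let $p=2$ and $f(t)=t^q-t$, where $q>1$ and $(n-2)q<n+2$. There is exactly one positive solution in $\R^n$, up to translation. It is $\varphi(\|x\|_K)$, where $\varphi$ is the profile of the Euclidean ground state.
\end{cor}

\begin{proof}
(i) The Sobolev inequality gives \eqref{tail}. By Theorem~\ref{global}, on a component of $\{u>0\}$ the profile satisfies
$$\varphi(\varrho)=T-\int_0^\varrho\left(s^{1-n}\int_0^st^{n-1}f(\varphi(t))\,dt\right)^{1/(p-1)}ds,$$
where $T=\varphi(0)>0$. Since $f$ is positive and locally Lipschitz on $(0,\infty)$, Gronwall's inequality shows that $T$ determines $\varphi$ as long as $\varphi>0$. For each $T$, one of the Aubin-Talenti profiles in the statement solves this equation. It is positive everywhere, so the component is $\R^n$.

(ii) Theorem~\ref{global} applies, and \eqref{ode} is the radial form of $-\Delta u=u^q-u$. By Kwong's theorem \cite{Kwo}, this equation has exactly one positive radial solution tending to $0$ at infinity. Conversely, that profile decays exponentially, together with its derivative, and yields a solution by \eqref{radial}.
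\end{proof}

\end{document}
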